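\documentclass[10pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[parfill]{parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\ZZ}{\mathscr{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{On the third moment of $L\big(\tfrac12,\chi_d\big)$ over rational function fields:\\
the square-root barrier and a term of size $q^{5D/12}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Diaconu proved that the cubic moment of quadratic Dirichlet $L$-functions of conductor of degree $D$ over $\F_q(T)$ has a secondary term of size $q^{3D/4}$, with an error $O(q^{(2/3+\delta)D})$. We lower the error to $O(q^{(1/2+\delta)D})$ for every odd $q$. For large fixed $q$ we go below the square root and determine the true exponent of the error. It is $5/12$, and it comes from a third main term.
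\end{abstract}

\tableofcontents

\section{Introduction}

{\bf Statement of the main results.} Let $\F$ be a finite field of odd cardinality $q$. For monic square-free $d_0\in\F[T]$, let $\chi_{d_0}=(d_0/\,\cdot\,)$ be the quadratic symbol, and put
\[
\mathscr M(D)=\sum_{\substack{d_0\ \mathrm{monic,\ sq.\ free}\\ \deg d_0=D}}L\big(\tfrac12,\chi_{d_0}\big)^3,
\qquad \W(\xi)=\sum_{D\ge0}\mathscr M(D)\,\xi^D .
\]
For $q\equiv1\pmod 4$, Diaconu \cite{Di} continued $\W$ to the disk $|\xi|<q^{-2/3}$. He showed that its poles there are $\xi=\pm q^{-1}$, of order seven, and the four simple poles with $\xi^4=q^{-3}$. Our first theorem shows that there are no others up to the square-root barrier.

\begin{thm}\label{A}
For every odd $q$, the function $(1-q^2\xi^2)^8(1-q^3\xi^4)\W(\xi)$ extends holomorphically to the disk $|\xi|<q^{-1/2}$.
\end{thm}

For large $q$ the barrier can be crossed, and new poles appear behind it.

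\begin{thm}\label{B}
There is an absolute constant $B>1$ with the following property. Let $q>B^2$ be odd, and put
\[
\eta=\frac{\log B}{\log q},\qquad \Theta=\frac{2}{5-2\eta}<\frac12 .
\]
Then $\W$ extends meromorphically to $|\xi|<q^{-\Theta}$, and every pole in this disk with $|\xi|\ge q^{-1/2}$ satisfies $\xi^{12}=q^{-5}$. If $q$ is sufficiently large, all twelve of these points lie in the disk and are poles of order exactly $14$.
\end{thm}

The asymptotic formulas follow. Here $\zeta(s)=(1-q^{1-s})^{-1}$.

\begin{thm}\label{C}
For every odd $q$ and every $\delta>0$,
\[
\mathscr M(D)=\frac{q^D}{\zeta(2)}\,Q(D,q)+q^{3D/4}R(D,q)+\mathscr E(D),\qquad
\mathscr E(D)\ll_{\delta,q}q^{(1/2+\delta)D},
\]
where $Q(D,q)$ is a polynomial in $D$ on each parity class and $R(D,q)$ has period $4$ in $D$. If $q$ is sufficiently large, then $\Theta<5/12$ and
\[
\mathscr E(D)=q^{5D/12}\sum_{\omega^{12}=1}\omega^{-D}P_\omega(D)+O_{\delta,q}\big(q^{(\Theta+\delta)D}\big),
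\]
with polynomials $P_\omega$ of degree exactly $13$, depending on $q$. Moreover, as $D\to\infty$ with $D\equiv4\pmod{12}$,
\[
\mathscr E(D)\sim C_q\,D^{13}q^{5D/12},\qquad\text{where}\quad
C_q=\frac{1+o(1)}{6^{13}\,13!\;q^{1/6}}\quad\text{as } q\to\infty .
\]
\end{thm}

For $q\equiv1\pmod4$, the functions $Q$ and $R$ are those of \cite[Theorem 1.2]{Di}. Thus $5/12$ is the best possible exponent in that theorem when $q$ is large. Note that $\Theta\to2/5$ as $q\to\infty$. The constant $B$ is effective but very large, and we have not tried to optimize it. For $q\le B^2$ we prove nothing beyond the exponent $1/2$.

{\bf Relation to previous work.} The secondary term was predicted by Diaconu, Goldfeld and Hoffstein \cite{DGH}. Florea \cite{F2} evaluated the cubic moment over $\F(T)$ with error exponent $3/4$. The secondary term was then established, with error exponent $2/3$, in \cite{Di} and, over the rationals, by Diaconu and Whitehead \cite{DW}. As far as we know, this exponent has not been lowered since; see the introduction of \cite{DIPP} for a recent survey. For large $q$, the main terms of all moments are known, with a small power saving, by \cite{BDPW} and \cite{MPPR}.

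Diaconu and Twiss \cite{DT} conjectured that the generating series of the moments continue to $|\xi|<q^{-1/2}$, motivated by a Lindel\"of hypothesis for twisted multiple Dirichlet series. Theorem \ref{A} proves this continuation for the cubic moment, and Proposition \ref{lindelof} gives an approximate form of that Lindel\"of hypothesis. A term below the square root is known for the first moment: it has size $q^{D/3}$ and was found by Florea \cite{F1}; see also \cite{Ju}.

{\bf Overview of the argument.} As in \cite{Di}, we recover $\W$ from twists of the Chinta--Gunnells multiple Dirichlet series of type $D_4$ \cite{CG}. The new steps are the following.

\begin{itemize}
\item At the center, the functional equation is a tensor product of local $3\times3$ matrices, which we diagonalize explicitly. This expresses $\W$ through series of conductor $c^4h^6$, with weights about $14^{\omega(c)}6^{\omega(h)}|c|^{-1/2-2w}|h|^{-1-3w}$. Here $\xi=q^{-w}$, and $\omega(c)$ is the number of prime factors of $c$. Related decompositions into twisted $p$-parts occur in \cite{Fr} and \cite{PW}.
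\item We sum over $c$ before taking absolute values. This sum is governed by $L(s,\chi)^{14}$, so it has square-root cancellation unless $\chi$ is constant. Theorem \ref{A} follows.
\item We bound the individual twisted series using Sawin's perverse sheaves \cite{Sa}. This lets us pass to the dual side of the functional equation, where the constant characters produce the factor $\zeta(6w-\frac32)^{14}$. Its pole is at $w=5/12$.
\end{itemize}

\section{Notation and preliminaries}

Let $\psi$ be the quadratic character of $\F$. For monic $d,m$, put $\Res(d,m)=\prod_{m(\beta)=0}d(\beta)$, so that $(d/m)=\psi(\Res(d,m))$. The places $v$ of $\F(T)$ are the monic irreducibles $p$ and the place $\infty$, of degree one. We write $|v|=q^{\deg v}$, and denote the place $T$ by $0$.

Local quantities are functions of a parameter $u$, and $t=u^2$ throughout. For such a function $g(x)=g(u,x)$ we write
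\[
g_v(x)=g(u_v,x_v),\qquad u_v=|v|^{-1/2},\quad x_v=x^{\deg v}.
\]
Implied constants in estimates for local quantities are absolute, for $0<t\le1/3$. All others may depend on $q$ and on a small number $\delta>0$, unless we let $q\to\infty$.

Let $\mathcal X$ be the set of characters $m\mapsto e^{\deg m}(d_0/m)$, with $e=\pm1$ and $d_0$ monic and square-free. By quadratic reciprocity, it is also the set of characters $m\mapsto e^{\deg m}(m/d_0)$. In either description, put $\chi(\infty)=e$ if $\deg d_0$ is even and $\chi(\infty)=0$ otherwise. The two characters $\chi^{e}$ with $d_0=1$ are called \emph{constant}.

Let $\Lambda(s,\chi)=\prod_v(1-\chi(v)|v|^{-s})^{-1}$. For a finite set $S\ni\infty$ of places, let $L^S(s,\chi)$ be the same product over $v\notin S$, and put $\deg S=\sum_{v\in S}\deg v$. With
\[
\gamma^{\pm1}(x)=\frac{1\mp ux}{1\mp u/x},\qquad \gamma^0(x)=x
\]
(the superscripts are labels), the functional equation reads
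\begin{equation}\label{feL}
L^S(s,\chi)=x^{-2}\prod_{v\in S}\gamma_v^{\chi(v)}(x)\prod_{p\notin S,\ \chi(p)=0}x_p\;\cdot L^S(1-s,\chi),\qquad x=q^{1/2-s}.
\end{equation}
The function $(1-qx^2)L^S(s,\chi)$ is a polynomial in $x$. For non-constant $\chi$, \cite[Theorem A.1]{Di} and the maximum principle give
\begin{equation}\label{LH}
L(s,\chi)\ll|d_0|^{\delta}\qquad(\Re s\ge\tfrac12).
\end{equation}

\subsection{The $p$-part}

Number the nodes of $D_4$ so that $4$ is the central one, and write $i\sim j$ for adjacent nodes. The reflection $\sigma_i$ acts on $\bx=(x_1,\dots,x_4)$ by $x_i\mapsto1/x_i$ and $x_j\mapsto x_ix_j$ for $j\sim i$. Thus $(\sigma_i\bx)^{\bk}=\bx^{\sigma_i\bk}$ for $\bk$ in the root lattice $\mathbb Z^4$. Put $|\bk|=\sum k_i$ and
\[
\mathcal D(\bx)=\prod_{\alpha>0}(1-q\bx^{2\alpha}),
\]
the product being over the positive roots.

Let $f(\mathbf z;q)=\sum a(\bk;q)\mathbf z^{\bk}$ be the rational function of \cite[Appendix B]{Di}. We use the following properties.

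\begin{enumerate}
\item[(P1)] $a(\bk;q)\in\mathbb Z[q]$. It equals $1$ if at most one $k_i$ is non-zero. It vanishes if $k_4$ and $k_1+k_2+k_3$ are both odd.
\item[(P2)] Fix $i$ and the $k_j$ with $j\ne i$, and put $n=\sum_{j\sim i}k_j$. Then $\sum_{k_i}a(\bk;q)z^{k_i}$ equals $P(\sqrt q\,z)/(1-z)$ for even $n$, and $P(\sqrt q\,z)$ for odd $n$. Here $P$ is a polynomial with $P(y)=y^{2\lfloor n/2\rfloor}P(1/y)$.
\item[(P3)] If $|\bk|\ge2$, then $a(\bk;q)$ has degree at most $|\bk|/2-1$.
\end{enumerate}

The first two are recorded in loc.\ cit. The third is read off from the formula given there. Indeed, in the variables $x_i=\sqrt q\,z_i$ the numerator of $f$ is $1+O(q^{-1})$ and the denominator is $1-q^{-1/2}\sum x_i+O(q^{-1})$.

The \emph{types} are the pairs $(0,0),(0,1),(1,0)$, which we identify in this order with the standard basis of $\mathbb C^3$. Split the series $f(u\bx;u^{-2})$ according to the type $(k_4,k_1+k_2+k_3)\bmod2$, and let $\mathbf f(\bx)$ be the resulting column vector. For $\phi\in\mathbb C^3$ put
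\[
\phi[\pm1]=\phi_1\pm\phi_2,\quad \phi[0]=\phi_3,\qquad
\phi\{\pm1\}=\phi_1\pm\phi_3,\quad \phi\{0\}=\phi_2 .
\]
Define symmetric $3\times3$ matrices $X(x)$, $Y(x)$ and $E$ by
\[
(X\phi)\{e\}=\gamma^e(x)\,\phi\{e\},\qquad (Y\phi)[e]=\gamma^e(x)\,\phi[e],\qquad (E\phi)[e]=(1-eu)^3\phi[e]\qquad(e=0,\pm1).
\]

\section{Multiple Dirichlet series}

Let $S\ni\infty$ be finite, and choose a type $\lambda_v=(i_v,j_v)$ for each $v\in S$. Let $\bm=(m_1,m_2,m_3,d)$ be a quadruple of monic polynomials prime to $S$. Put $m=m_1m_2m_3$, and $(i_p,j_p)=(\operatorname{ord}_pd,\operatorname{ord}_pm)$ for $p\notin S$. Define
\begin{equation}\label{H}
H^\lambda(\bm)=\prod_{p\notin S}a(\operatorname{ord}_p\bm;|p|)\prod_{p\ne p'}\Big(\frac p{p'}\Big)^{i_pj_{p'}},
\qquad
Z^S(\bx;\lambda)=\sum_{\bm}H^\lambda(\bm)\,(q^{-1/2}\bx)^{\deg\bm}.
\end{equation}
The second product includes the primes in $S$, and the sum is restricted by
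\begin{equation}\label{parity}
\sum_p(i_p,j_p)\deg p\equiv\lambda_\infty\pmod 2 .
\end{equation}
Up to normalization, these are the series of \cite[Section 3]{Di}, split into parity classes. We extend $Z^S(\bx;\,\cdot\,)$ linearly to $\bigotimes_{v\in S}\mathbb C^3$.

By (P1), the symbol in a non-zero term is $(d_0/n_0)$, where $d_0$ and $n_0$ are the products of the primes with $i_p$ odd and with $j_p$ odd, respectively. Detect the condition on $\deg n_0$ by $\frac12\sum_{e=\pm1}e^{j_\infty+\deg n_0}$, or the condition on $\deg d_0$ in the same way. This gives two expansions:
\begin{equation}\label{two}
2Z^S(\bx;\lambda)=\sum_{\chi\in\mathcal X}\prod_{v\in S}\lambda_v[\chi(v)]\prod_{p\notin S}\mathbf f_p(\bx)[\chi(p)]
=\sum_{\chi\in\mathcal X}\prod_{v\in S}\lambda_v\{\chi(v)\}\prod_{p\notin S}\mathbf f_p(\bx)\{\chi(p)\}.
\end{equation}

\subsection{Functional equations and analytic continuation}

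The next proposition is essentially known \cite{Di,Fr}. We include a proof because we need the degree bound and all odd $q$. The support argument is in the style of \cite{CFG}.

\begin{prop}\label{rational}
The series $\mathcal D(\bx)Z^S(\bx;\lambda)$ is a polynomial of total degree at most $28\deg S$. Moreover,
\begin{align*}
Z^S(\bx;\otimes\phi_v)&=x_4^{-2}\,Z^S\big(\sigma_4\bx;\otimes X_v(x_4)\phi_v\big),\\
Z^S(\bx;\otimes\phi_v)&=x_i^{-2}\,Z^S\big(\sigma_i\bx;\otimes Y_v(x_i)\phi_v\big)\qquad(i=1,2,3).
\end{align*}
\end{prop}

\begin{proof}
Take the coefficient of a monomial in $x_1,x_2,x_3$ in the second expansion \eqref{two}, and write $x_4=q^{1/2-w}$. By (P1) and (P2), this coefficient is a finite sum, over $\chi$ and $m_1,m_2,m_3$, of terms
\[
\prod_{v\in S}\lambda_v\{\chi(v)\}\cdot L^S(w,\chi)P(x_4).
\]
Here $P$ is a polynomial with $P(y)=y^{r}P(1/y)$, where $r=\deg m-\sum_{p\notin S,\,\chi(p)=0}\deg p$. Now \eqref{feL} gives the first functional equation, coefficient by coefficient. The others follow in the same way from the first expansion.

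Let $N(\bx)$ be the vector of all the series $\mathcal D(\bx)Z^S(\bx;\lambda)$. Its coefficient at any monomial in the $x_j$, $j\neq i$, is a polynomial in $x_i$. Since $\mathcal D(\bx)/\mathcal D(\sigma_i\bx)=(1-qx_i^2)/(1-qx_i^{-2})$, we have $N(\bx)=R_i(x_i)N(\sigma_i\bx)$, where the rational matrix $R_i(x)$ is $O(|x|^{\deg S})$ as $x\to\infty$.

Expand $R_i$ in powers of $1/x$. We see that if $\bk$ is in the support of $N$, then so is $\sigma_i\bk+j\alpha_i$ for some $j\le\deg S$, where $\alpha_i$ is the simple root. Iterate this along a reduced word for the longest element of the Weyl group, which acts as $-1$. The support then contains $-\bk+\sum_{\alpha>0}j_\alpha\alpha$, with all $j_\alpha\le\deg S$. This vector is non-negative, and $\sum_{\alpha>0}\alpha=(6,6,6,10)$. Hence $|\bk|\le28\deg S$.
\end{proof}

\subsection{The functional equation at the center}

Apply $\sigma_4$, $\sigma_1\sigma_2\sigma_3$, $\sigma_4$, $\sigma_1\sigma_2\sigma_3$, $\sigma_4$ in turn, with $x_1=x_2=x_3$. The pair $(x_1,x_4)$ runs through
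\[
(1,x),\ (x,x^{-1}),\ (x^{-1},x^2),\ (x,x^{-2}),\ (x^{-1},x),\ (1,x^{-1}).
\]
The polynomial $\mathcal D$ does not vanish identically on any of these curves, so
\begin{equation}\label{feM}
Z^S(1,1,1,x;\otimes\phi_v)=x^{-20}Z^S\big(1,1,1,x^{-1};\otimes M_v(x)\phi_v\big),
\end{equation}
where $M(x)=X(x)Y(x)^3X(x^2)Y(x)^3X(x)$. The following explicit calculation is carried out in the appendix.

\begin{lem}\label{G}
There is a matrix $G(x)$ over $\mathbb Z[u,x]$, with rows $g_0,g_4,g_6$, such that $G\equiv I\pmod{ux}$,
\[
\det G=(1-tx^2)^8(1-tx^4),\qquad G(1/x)\,E\,M(x)=\operatorname{diag}(1,x^4,x^6)\,G(x)\,E .
\]
Let $F_0,F_4,F_6$ be the columns of $G^{-1}$. Then $F_0(x)=E\,\mathbf f(1,1,1,x)$, and for $|x|\le1$,
\begin{equation}\label{Fest}
(F_0,F_4,F_6)=I+O(u|x|),\qquad F_0(x)[\pm1]=1+O(t|x|^2).
\end{equation}
\end{lem}

Let $\phi=(\phi_v)$ be a family of vectors over $\mathbb C[[x]]$, with $\phi_v\equiv(1,0,0)\pmod{x_v}$ for almost all $v$. Define the formal power series
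\begin{equation}\label{bracket}
\langle\phi\rangle=\sum_{\chi\in\mathcal X}\Lambda\big(\tfrac12,\chi\big)^3\prod_v\phi_v[\chi(v)].
\end{equation}
It is linear in each $\phi_v$. If $\phi_p=F_{0,p}$ for all $p\notin S$, then \eqref{two} gives
\begin{equation}\label{link}
\langle\phi\rangle=2Z^S\big(1,1,1,x;\otimes_{v\in S}E_v^{-1}\phi_v\big).
\end{equation}

Now let $c,h$ be monic with $ch$ square-free, and let $\nu\in\{0,4,6\}$. Put $\kappa(p)=4$ for $p\mid c$, $\kappa(p)=6$ for $p\mid h$, $\kappa(\infty)=\nu$, and $\kappa(p)=0$ otherwise. Our twisted series is
\[
\ZZ(x;c,h,\nu)=\big\langle(F_{\kappa(v),v}(x))_v\big\rangle .
\]
Set $\Delta(x)=(1-qx^2)^8(1-qx^4)$ and $\Delta^*(x)=x^{20}\Delta(x)\Delta(1/x)$.

\begin{prop}\label{scalar}
The function $\ZZ(x)=\ZZ(x;c,h,\nu)$ is rational, and $\Delta\ZZ$ has no poles in $|x|\le1$. With $N=4\deg c+6\deg h+\nu$, we have
\[
\ZZ(x)=x^{N-20}\ZZ(1/x).
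\]
Consequently $P=\Delta^*\ZZ$ is a polynomial with $P(x)=x^{N+20}P(1/x)$.
\end{prop}

\begin{proof}
We have $\mathcal D(1,1,1,x)=(1-q)^3\Delta(x)$, and the $F_\kappa$ have no poles in $|x|\le1$. So the first assertion follows from \eqref{link} and Proposition \ref{rational}. By Lemma \ref{G}, $M(x)E^{-1}F_\kappa(x)=x^\kappa E^{-1}F_\kappa(1/x)$, and \eqref{feM} gives the functional equation. Finally, $P$ has no poles in $|x|\le1$, hence by symmetry none in $\mathbb C$.
\end{proof}

\section{Sieving}

Let $\varphi_p=(1,0,u_px_p)$ and $\varphi_\infty=\frac12\big((1-u_\infty)^3,(1-u_\infty)^3,1\big)$. Then
\[
\W(q^{-1/2}x)=\langle\varphi\rangle .
\]
Indeed, for even $\deg d_0$ the vector $\varphi_\infty$ selects $e=1$ and removes the Euler factor at infinity. For odd $\deg d_0$ it averages over $e=\pm1$. The two signs give the same moment, because the substitution $T\mapsto\theta T$, with $\theta\in\F^\times$ a non-square, exchanges them.

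We have $(1,0,ux)=b_0F_0+b_4F_4+b_6F_6$ with $b_\kappa=g_\kappa\cdot(1,0,ux)$. The formulas in the appendix give
\begin{align*}
b_0&=1-(14+6t)tx^2-(1+84t+14t^2+t^3)tx^4-(70+76t+14t^2)t^2x^6\\
&\qquad-(84+23t)t^3x^8-(6+14t)t^3x^{10},\\
b_4&=u^3x^2\big(14+t+(14+6t)tx^2+14t^2x^4\big),\\
b_6&=u^5x^3(6+t^2x^2).
\end{align*}
Put $\rho=(1-tx^2)^{14}(1-tx^4)$, and write
\[
b_0=\rho\beta_0,\qquad b_4=\rho\,u^3x^2\beta_4,\qquad b_6=\rho\,u^5x^3\beta_6 .
\]
For $|x|\le t^{-1/10}$ the function $\rho$ is bounded away from zero, and
\begin{equation}\label{beta}
\beta_0=1+O(t^{7/5}),\qquad\beta_4=14+O(t^{3/5}),\qquad\beta_6=O(1).
\end{equation}
Hence the product $\beta(x;c,h)=\prod_p\beta_{\kappa(p),p}(x)$ is holomorphic for $|x|<q^{1/10}$, and is $O(|ch|^\delta)$ there. We group the twists according to the degree of $c$:
\[
\Sigma_{k,h,\nu}(x,y)=\sum_{\deg c=k}\beta(x;c,h)\,\ZZ(y;c,h,\nu).
\]
Let $r_\nu(x)=g_{\nu,\infty}(x)\cdot\varphi_\infty$, a polynomial in $x$. Since $\prod_p\rho_p(x)=(1-x^2)^{14}(1-x^4)$, expanding $\langle\varphi\rangle$ by multilinearity gives the identity of formal power series
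\begin{equation}\label{sieve}
\W(q^{-1/2}x)=(1-x^2)^{14}(1-x^4)\sum_\nu r_\nu(x)\sum_{k\ge0}\sum_h
\frac{x^{2k+3\deg h}}{q^{3k/2}\,|h|^{5/2}}\;\Sigma_{k,h,\nu}(x,x).
\end{equation}

\section{Estimates}

\subsection{Cancellation in the sum over twists}

Write $\Sigma_{k,h,\nu}=\Sigma^0+\Sigma'$, where $\Sigma^0$ is the contribution of the two constant characters in \eqref{bracket}.

\begin{prop}\label{average}
The series $\Sigma^0(x,y)$ converges for $|y|<1$. Uniformly for $|x|<q^{1/10}$,
\begin{align*}
\Sigma^0(x,y)&\ll q^{(1+\delta)k}|h|^\delta&&(|y|\le q^{-\delta}),\\
\Sigma'(x,y)&\ll q^{(1/2+\delta)k}|h|^\delta&&(|y|\le q^{-1/2-\delta}).
\end{align*}
\end{prop}

\begin{proof}
For constant $\chi$ and $|y|\le q^{-\delta}$, the factors in \eqref{bracket} at $p\nmid ch$ are $1+O(|p|^{-1-2\delta})$ by \eqref{Fest}, and the others are $O(1)$. Summing trivially over $c$ gives the first bound.

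Let $\chi$ be non-constant and $|y|\le q^{-1/2-\delta}$. Its contribution to $\Sigma'$ is the product of $\Lambda(\frac12,\chi)^3$, of bounded factors at $\infty$ and at each $p\mid h$, and of the coefficient of $q^{-ks}$ in
\[
\prod_{p\nmid h}\Big(\beta_{0,p}(x)F_{0,p}(y)[\chi(p)]+|p|^{-s}\beta_{4,p}(x)F_{4,p}(y)[\chi(p)]\Big).
\]
Let $\Re s\ge\frac12+\delta$. By \eqref{Fest} and \eqref{beta}, the factor at $p\nmid d_0$ is $1+14\chi(p)|p|^{-s}+O(|p|^{-11/10})$. The factor at $p\mid d_0$ is $O(|p|^{-1-\delta})$. So the product is $L(s,\chi)^{14}$ times an Euler product that converges absolutely in this half-plane. By \eqref{LH} and Cauchy's inequality, the contribution of $\chi$ is
\[
\ll q^{(1/2+\delta)k}\,|d_0h|^{\delta/4}\,|d_0/(d_0,h)|^{-1-\delta}.
\]
Summing over $d_0$ gives the second bound.
\end{proof}

\subsection{A Lindel\"of-type bound}

This subsection is not needed for Theorem \ref{A}.

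\begin{prop}\label{lindelof}
There is an absolute constant $B>1$ such that $\Delta(y)\ZZ(y;c,h,\nu)\ll B^{\deg ch}$ for $|y|\le1$.
\end{prop}

Let $\mathcal R$ be the ring of functions $n\mapsto\sum r_\alpha\alpha^n$ on the positive integers, where the sum is finite, $\alpha\in\mathbb C^\times$ and $r_\alpha\in\mathbb Z$. The $r_\alpha$ are determined by the function. Its \emph{length} is $\sum|r_\alpha|$. It has \emph{weight $\le w$} if $|\alpha|\le q^{w/2}$ whenever $r_\alpha\ne0$. The involution $\alpha\mapsto\alpha^{-1}$ of $\mathcal R$ is denoted by $\vee$. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ with $\ell\nmid q$, so that a complex of Frobenius modules has a class in $\mathcal R$. Cohomology is taken over $\overline\F$.

Assume from now on that $0,\infty\in S$. Extend the constant field to $\F_{q^n}$, giving each place above $v\in S$ the type $\lambda_v$. This does not change $\deg S$. In this way we regard the coefficients of $Z^S$ and $\mathcal D$ as functions of $n$. We bound first their length, by a standard method (cf.\ \cite{EVW,ETW}), and then their weight.

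\begin{lem}\label{length}
The coefficient of $\bx^{\bk}$ in $Z^S(\bx;\lambda)$ lies in $\mathcal R$ and has length at most $B_1^{|\bk|+\deg S}$, with $B_1$ absolute.
\end{lem}

\begin{proof}
Label each root of $dm$ by its vector of multiplicities in $\bm$. Consider the quadruples with $r$ distinct roots and a given multiset of labels $\bn_1,\dots,\bn_r$, where $\sum\bn_i=\bk$. They are the rational points of a finite \'etale cover $C$ of the space of $r$ distinct unordered points in $\mathbb P^1\setminus S$. The degree of the cover is the number of orderings of the labels. We may assume that no polynomial $a(\bn_i;q)$ is zero. By (P1), the symbol in \eqref{H} is then $\psi$ of a product of resultants, so it is the trace function of a Kummer sheaf on $C$.

Write $a(\bn;q)=\sum c_jq^j$. Let $W_{\bn}$ be the super vector space with $|c_j|$ copies of $\overline{\mathbb Q}_\ell(-j)$, even or odd according to the sign of $c_j$. Since $f$ is rational, $\dim W_{\bn}\le B_2^{|\bn|}$ for an absolute $B_2$. The first product in \eqref{H} is the supertrace function of the local system on $C$ with fiber $\bigotimes W_{\bn_i}$. Indeed, a Frobenius orbit of $l$ roots labeled $\bn$ contributes $a(\bn;q^l)$ to the supertrace. By the trace formula, it suffices to bound the compactly supported Betti numbers of the tensor product of these two sheaves.

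On the ordered configuration space, this tensor product is geometrically a sum of copies of a quadratic Kummer sheaf. That space lifts to the Witt vectors as the complement of a relative normal crossings divisor in a smooth proper scheme, and the sheaf lifts and is tame. So the cohomology, with its symmetric group action, may be computed over $\mathbb C$; see \cite[Proposition 7.7]{EVW}.

Over $\mathbb C$, order the $r$ points and the $s=\deg S-1$ finite punctures lexicographically by real and imaginary part. Record which are punctures, and which consecutive pairs have the same real part. This stratifies the unordered configuration space into at most $4^{r+s}$ open cells. There are at most $8^{|\bk|}$ ordered decompositions of $\bk$ into non-zero labels. The total length is therefore at most $(8B_2)^{|\bk|}4^{|\bk|+\deg S}$.
\end{proof}

Write $H$ for $H^\lambda$ when $S=\{\infty\}$. The quadruples of degree $\bk$ form an affine space $\mathbb A^{\bk}$. Let $\mathrm{IC}_{\bk}$ be the intermediate extension to $\mathbb A^{\bk}$ of $\mathcal L_\psi(\Res(d,m))[|\bk|](|\bk|/2)$. It is perverse, self-dual and pure of weight zero.

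\begin{lem}\label{IC}
The trace function of $\mathrm{IC}_{\bk}$ is $(-q^{-1/2})^{|\bk|}H$.
\end{lem}

\begin{proof}
Sawin \cite[Theorem 1.1]{Sa} proves that the unshifted, untwisted trace functions form the unique system of coefficients satisfying five axioms, which are also listed in \cite[\S1.2]{SW}. Four of them are twisted multiplicativity, normalization, the shape of the prime-power coefficients, and dominance. For $H$ these hold by \eqref{H}, (P1) and (P3). The remaining one is the local-to-global identity
\[
\sum_{\deg\bm=\bk}H(\bm)=q^{|\bk|}a(\bk;1/q),
\]
which we now check for every odd $q$.

Both sides satisfy (P2) with $1-qz$ in place of $1-z$. For the right side, substitute $(qz,1/q)$ for $(z,q)$. For the left side, argue as in Proposition \ref{rational}; the characters that occur have $\chi(\infty)=1$ for even $n$ and $\chi(\infty)=0$ for odd $n$. Suppose the two sides differ at some $\bk$, with $|\bk|$ minimal. The symmetry of $P$, applied to the difference, forces $2k_i\le\sum_{j\sim i}k_j$ for every $i$. The Cartan matrix is positive definite, so $\bk=0$. But there both sides equal $1$.
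\end{proof}

\begin{lem}\label{weight}
All coefficients of $\mathcal D(\bx)Z^S(\bx;\lambda)$ have weight $\le w_1$, where $w_1$ is independent of $S$ and $\lambda$.
\end{lem}

\begin{proof}
We use the standard theory of perverse sheaves and weights \cite{BBD}. We also use the contraction principle (see \cite{Br}): if $\mathbb G_m$ acts linearly with positive weights on an affine space, then the cohomology of an equivariant complex is its stalk at the origin.

\emph{Step 1: the sheaves.} Let $\mathbb P^{\bk}=\prod_i\operatorname{Sym}^{k_i}\mathbb P^1$ be the space of quadruples of effective divisors. Let $U^S_{\bk}\subset V_{\bk}\subset\mathbb P^{\bk}$ be the loci of quadruples avoiding $S$ and avoiding $0$, respectively. Both are affine. Let $c_1$ and $c_2$ be the products of the primes $p\in S$ with $i_p=1$ and with $j_p=1$, respectively. On $U^S_{\bk}$ consider
\[
K^\lambda_{\bk}=\mathrm{IC}_{\bk}\otimes\mathcal L_\psi\big(\Res(c_1,c_2m)\Res(d,c_2)\big).
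\]
It is self-dual, and its trace function is $(-q^{-1/2})^{|\bk|}H^\lambda$. Extend it by zero to $V_{\bk}$, where it is perverse of weights $\le0$. The inclusion $j:V_{\bk}\to\mathbb P^{\bk}$ is affine, so $J^\lambda_{\bk}=Rj_*K^\lambda_{\bk}$ is perverse. The definition of $K_{\bk}^\lambda$ also makes sense for $\lambda_0=(1,1)$, if the factor $\Res(T,T)$ is omitted.

Let $\mathbf A(\bx)$ be the $3\times3$ matrix with entries $Z^{\{0,\infty\}}(\bx;\lambda_0,\lambda_\infty)$, the rows being indexed by $\lambda_0$. By Proposition \ref{rational}, $\mathcal D\mathbf A$ is a polynomial. The coefficients of $1/\mathcal D^\vee=\prod(1-q^{-1}\bx^{2\alpha})^{-1}$ have weight $\le0$. Hence all coefficients of $\mathbf A^\vee$ have weight $\le w_0$, for some fixed $w_0$.

For a type $\lambda_0$ and a degree $\bn$, put
\[
\Gamma_{\bn}^{\lambda_0}=R\Gamma\big(U_{\bn}^{\{0,\infty\}},K_{\bn}^{\lambda_0}\big),\qquad
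\lambda_0'\equiv\lambda_0+(n_4,n_1+n_2+n_3)\pmod2 .
\]
By duality, the class of $\Gamma_{\bn}^{\lambda_0}$ is obtained by applying $\vee$ to that of the compactly supported cohomology. If $\lambda_0'\neq(1,1)$, it is therefore $(-1)^{|\bn|}$ times the coefficient of $\bx^{\bn}$ in $\mathbf A^\vee_{\lambda_0,\lambda_0'}$. If $\lambda'_0=(1,1)$, it is zero. Indeed, in that case multiplying all roots by a non-square changes the sign of $H^{\lambda_0}$, over every extension of $\F$.

\emph{Step 2: the stalks.} Every point of $\mathbb P^{\bk}$ is uniquely of the form $\bn\cdot0+\mathbf y$, with $\mathbf y\in V_{\bk-\bn}$. Let $\lambda'$ be $\lambda$ with $\lambda_0$ replaced by $\lambda_0'$. We claim that, compatibly with Frobenius,
\begin{equation}\label{stalk}
(J^\lambda_{\bk})_{\bn\cdot0+\mathbf y}\cong\Gamma_{\bn}^{\lambda_0}\otimes(K^{\lambda'}_{\bk-\bn})_{\mathbf y}.
\end{equation}

The addition map $\mathbb A^{\bn}\times V_{\bk-\bn}\to\mathbb P^{\bk}$ is \'etale at $(\bn\cdot0,\mathbf y)$. Pull back the function $\Res(c_1d,c_2m)$ and write it as a product of differences of roots. Call a root \emph{near} if it belongs to the first factor or comes from $T\mid c_1c_2$, and \emph{far} otherwise. The differences of near roots give the function defining $K_{\bn}^{\lambda_0}$. A near root $\alpha$ and a far root $\beta$ contribute $\pm\beta(1-\alpha/\beta)$. The factors $\pm\beta$ and the differences of far roots give, up to squares, the function defining $K_{\bk-\bn}^{\lambda'}$. The product of the factors $1-\alpha/\beta$ is regular at $(\bn\cdot0,\mathbf y)$, even if $\mathbf y$ meets $\infty$, and equals $1$ there. So it is a square in the henselization at that point.

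Intermediate extension and extension by zero commute with \'etale pullback and external products. Hence the pullback of $K^\lambda_{\bk}$ is locally $K_{\bn}^{\lambda_0}\boxtimes K_{\bk-\bn}^{\lambda'}$. The preimage of $V_{\bk}$ is $U_{\bn}^{\{0,\infty\}}\times V_{\bk-\bn}$. The sheaf $K_{\bn}^{\lambda_0}$ is equivariant for the action of $g\in\mathbb G_m$ that multiplies all roots by $g^2$. The K\"unneth formula and the contraction principle now give \eqref{stalk}.

\emph{Step 3: $J^\lambda_{\bk}$ has weights $\le w_0$.} Take a simple constituent of largest weight $w$. Let its support $\Omega$ have dimension $s$, and let $\bn\cdot0+\mathbf y$ be a general closed point of $\Omega$. Constituents whose support strictly contains $\Omega$ have stalks there in degrees $<-s$, hence of weights $<w-s$. Constituents with support $\Omega$ have stalks in degree $-s$ only, so they cannot cancel one another. The other constituents have zero stalk. Thus an eigenvalue of weight $w-s$ occurs in the class of the stalk of $J^\lambda_{\bk}$.

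On the other hand, $\mathbf y$ is a general point of an $s$-dimensional subvariety, and $K^{\lambda'}_{\bk-\bn}$ is perverse of weights $\le0$. So its stalk at $\mathbf y$ lies in degrees $\le-s$ and has weights $\le-s$. By \eqref{stalk} and Step 1, $w-s\le w_0-s$.

\emph{Step 4: conclusion.} The group $H^i(\mathbb P^{\bk},J^\lambda_{\bk})=H^i(V_{\bk},K^\lambda_{\bk})$ has weights $\le w_0+i$ by Deligne's theorem. It vanishes for $i>0$ by Artin's theorem. So all coefficients of
\[
Z^S_*(\bx;\lambda)=\sum_{\bk}(-1)^{|\bk|}\big[R\Gamma(V_{\bk},K^\lambda_{\bk})\big]\bx^{\bk}
\]
have weight $\le w_0$. Here $\bk$ runs over the degrees allowed by \eqref{parity}.

Fix the types at the places other than $0$, and regard $Z^S$ and $Z^S_*$ as column vectors indexed by $\lambda_0$. The pairs $(\lambda,\bk)$ and $(\lambda',\bk-\bn)$ give the same type at infinity. Hence the trace formula on $\mathbb P^{\bk}$ and \eqref{stalk} yield
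\[
Z^S_*=\mathbf A^\vee Z^S .
\]
For $S=\{0,\infty\}$, contract $V_{\bk}$ to the point $\bk\cdot\infty$. The stalk of $K_{\bk}^\lambda$ there is zero unless $\bk=0$. The last identity thus becomes $\mathbf A^\vee\mathbf A=I$. For general $S$ we conclude that
\[
\mathcal DZ^S=(\mathcal D\mathbf A)\,Z_*^S .
\]
Since $\mathcal D\mathbf A$ is a fixed polynomial matrix, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lindelof}]
Let $S$ consist of $0$, $\infty$ and the primes dividing $ch$. By Proposition \ref{rational}, the polynomial $\mathcal DZ^S(\bx;\lambda)$ has $O((\deg S)^4)$ coefficients. Each has length at most $2^{12}B_1^{29\deg S}$ and weight $\le w_1$. Evaluating at $n=1$, we get
\[
\mathcal D(\bx)Z^S(\bx;\lambda)\ll(2B_1^{29})^{\deg S}\qquad(|x_i|\le1).
\]
The entries of $E^{-1}F_\kappa(y)$ are absolutely bounded for $|y|\le1$. The proposition now follows from \eqref{link}.
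\end{proof}

\section{Proof of Theorem \ref{A}}

Fix $|x|<1$, and let $N=4k+6\deg h+\nu$. By Proposition \ref{scalar},
\[
\Delta^*(y)\Sigma_{k,h,\nu}(x,y)=\sum_{n=0}^{N+20}A_ny^n,\qquad A_n=A_{N+20-n}.
\]
Apply Cauchy's inequality separately to $\Delta^*\Sigma^0$ and $\Delta^*\Sigma'$, using Proposition \ref{average}. For $n\le N/2+10$ this gives
\[
A_n\ll q^{\delta N}\big(q^k+q^{(k+n)/2}\big)\ll q^{\delta N}q^{3k/2}|h|^{3/2}.
\]
By symmetry, the last bound holds for all $n$. So after multiplication by $\Delta^*(x)$, the term $(k,h)$ of \eqref{sieve} is holomorphic in $|x|<1$ and is
\[
\ll(N+1)\,|h|^{-1}\big(q^{2\delta}|x|\big)^{2k+3\deg h}.
\]
As $\delta$ is arbitrary, the sum converges locally uniformly in $|x|<1$. Its Taylor series is the formal sum. Hence $\Delta^*(x)\W(q^{-1/2}x)$ is holomorphic in the unit disk. The factor $x^{20}\Delta(1/x)=(x^2-q)^8(x^4-q)$ has no zeros there, and the theorem follows on putting $x=q^{1/2}\xi$. \qed

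\section{Proof of Theorem \ref{B}}

Take $B$ from Proposition \ref{lindelof}, so that $0<\eta<\frac12$. Write $|x|=q^\tau$, and put
\[
\tau_1=\frac{1-2\eta}{12},\qquad\tau_2=\frac12-\Theta=\frac{1-2\eta}{10-4\eta}.
\]
Then $0<\tau_1<\tau_2<\frac1{10}$. Note that $\Delta(y)$ is bounded away from zero for $q^{-1/10}\le|y|\le1$.

\emph{Crossing the unit circle.} Summing Proposition \ref{lindelof} over $c$ gives
\begin{equation}\label{trivial}
\Delta(y)\Sigma_{k,h,\nu}(x,y)\ll q^{(1+\eta+\delta)k}|h|^{\eta+\delta}\qquad(|x|<q^{1/10},\ |y|\le1).
\end{equation}
By Proposition \ref{scalar}, the term $(k,h)$ of \eqref{sieve} equals
\begin{equation}\label{dual}
x^{\nu-20}\,\frac{x^{6k+9\deg h}}{q^{3k/2}\,|h|^{5/2}}\;\Sigma_{k,h,\nu}(x,1/x).
\end{equation}
For $0\le\tau<\frac1{10}$ it is therefore
\[
\ll q^{(\eta-1/2+6\tau+\delta)k}\,|h|^{\eta-5/2+9\tau+\delta}.
\]
For $-\frac1{10}\le\tau\le0$, this bound with $\tau$ replaced by $0$ follows directly from \eqref{trivial}. The sum over $h$ converges because $\eta+9\tau<\frac75$. Thus \eqref{sieve} converges locally uniformly for $-\frac1{10}<\tau<\tau_1$, and continues $\W$ holomorphically to this annulus.

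For $0<\tau<\tau_1$ we insert $\Sigma=\Sigma^0+\Sigma'$ in \eqref{dual}, and continue the two resulting sums separately.

\emph{The non-constant characters.} The function $\Delta(y)\Sigma'(x,y)$ is holomorphic in $|y|<1$. By Proposition \ref{average}, it satisfies the bound \eqref{trivial} on $|y|=q^{-\delta}$, and is $O(q^{(1/2+\delta)k}|h|^\delta)$ on $|y|=q^{-1/2-\delta}$. For $\tau>\delta$, Hadamard's three circles theorem gives
\[
\Sigma'(x,1/x)\ll q^{(\tau+(1-2\tau)(1+\eta)+O(\delta))k}\,|h|^{\eta+\delta}.
\]
The exponent of $q^k$ in \eqref{dual} is now $\eta-\frac12+(5-2\eta)\tau+O(\delta)$. So this part is holomorphic for $0<\tau<\tau_2$.

\emph{The constant characters.} For $0<\tau<\tau_1$ the sum over $c$ and $h$ converges absolutely and factors. It contributes
\begin{equation}\label{diag}
(1-x^2)^{14}(1-x^4)\,x^{-20}\sum_{e=\pm1}\Lambda\big(\tfrac12,\chi^e\big)^3\,\Psi[e]\prod_p\Phi_p[e^{\deg p}],
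\end{equation}
where
\[
\Psi=\sum_\nu r_\nu(x)\,x^\nu F_{\nu,\infty}(1/x),\qquad
\Phi=\beta_0F_0(1/x)+u^3x^6\beta_4F_4(1/x)+u^5x^9\beta_6F_6(1/x).
\]
For $1\le|x|\le t^{-1/10}$ we have $|u^3x^6|\le t^{9/10}$ and $|u^5x^9|\le t^{8/5}$. So \eqref{Fest} and \eqref{beta} give
\[
\Phi[e]\,(1-eu^3x^6)^{14}=1+O\big(t|x|^{-2}+t^{7/5}\big).
\]
Since $\prod_p(1-e^{\deg p}u_p^3x_p^6)=1-eq^{-1/2}x^6$, it follows that
\[
\prod_p\Phi_p[e^{\deg p}]=\frac{\Pi_e(x)}{(1-eq^{-1/2}x^6)^{14}},\qquad
\Pi_e(x)=\prod_p\Big(1+O\big(|p|^{-1-2\tau}\big)\Big).
\]
The product $\Pi_e$ is holomorphic for $0<\tau<\frac1{10}$. Hence \eqref{diag} is meromorphic in this annulus, with poles only where $x^{12}=q$, that is, where $\xi^{12}=q^{-5}$. This proves the continuation.

\emph{The order of the poles.} Let $\omega^{12}=1$, $x=\omega q^{1/12}$ and $e=\omega^6$. This point lies in our region once $\eta<\frac1{10}$. Let $q\to\infty$, and note that $u_\infty=|x|^{-6}$. The formulas in the appendix give $r_0=O(|x|)$ and $r_4,r_6=\frac12+o(1)$. By \eqref{Fest}, $x^6F_{6,\infty}(1/x)[e]=O(1/|x|)$. Therefore
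\[
\Psi[e]\sim\tfrac12\,e\,x^4=\tfrac12\,e\,\omega^4q^{1/3}.
\]
We also have $\Pi_e(x)=1+O(q^{-1/6})$, and
\[
(1-x^2)^{14}(1-x^4)x^{-20}\sim-q,\qquad
\Lambda\big(\tfrac12,\chi^e\big)=\frac1{(1-eq^{1/2})(1-eq^{-1/2})}\sim-eq^{-1/2}.
\]
With $\xi_\omega=\omega q^{-5/12}$, we obtain
\begin{equation}\label{lead}
\lim_{\xi\to\xi_\omega}(1-\xi/\xi_\omega)^{14}\,\W(\xi)=\frac{\omega^4\,(1+o(1))}{2\cdot6^{14}\,q^{1/6}}.
\end{equation}
This is non-zero for large $q$, which completes the proof. \qed

\section{Proof of Theorem \ref{C}}

Write $\mathscr M(D)$ as the integral of $(2\pi i)^{-1}\W(\xi)\xi^{-D-1}$ over a small circle. By Theorem \ref{A}, we may enlarge the circle to $|\xi|=q^{-1/2-\delta}$, where the integral is $O(q^{(1/2+\delta)D})$. The poles at $\xi=\pm q^{-1}$ give the first term of the formula. The poles at $\xi^4=q^{-3}$ are at most simple, and give the second.

For large $q$, Theorem \ref{B} lets us move on to $|\xi|=q^{-\Theta-\delta}$. The pole $\xi_\omega$ contributes $q^{5D/12}\omega^{-D}P_\omega(D)$, where $P_\omega$ has degree $13$ and its leading coefficient is \eqref{lead} divided by $13!$. For $D\equiv4\pmod{12}$ we have $\omega^{4-D}=1$ for every $\omega$. Adding the twelve contributions gives the stated value of $C_q$. \qed

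\appendix
\section{Appendix}

We prove Lemma \ref{G}. The rows of $G$ are
\begin{align*}
g_6={}&\big(-ux,\ \ t^2x^3,\ \ 1+6t^2x^2+t^4x^4\big),\\
g_4={}&\big(-u^3x^4(6+tx^2),\ \ 1+6tx^2,\ \ tx\,(14+t+(6+14t+6t^2)x^2+t(1+14t)x^4)\big),
\end{align*}
and $g_0=(g_{01},g_{02},g_{03})$, where
\begin{align*}
g_{01}={}&1+22tx^4+t(14+6t)x^6+t(1+14t)x^8,\\
g_{02}={}&-u\big((14+t)x^2+(6+14t)x^4+22tx^6+t^2x^{10}\big),\\
g_{03}={}&-ux\big(14+6t+(23+84t+14t^2+t^3)x^2+(14+76t+76t^2+14t^3)x^4\\
&\qquad\quad+(1+14t+84t^2+23t^3)x^6+t^2(6+14t)x^8\big).
\end{align*}
Clearly $G\equiv I\pmod{ux}$. Put $h_\kappa(x)=Y(x)^3X(x)E\,g_\kappa(1/x)^{\mathsf T}$. Direct multiplication gives
\[
h_\kappa\{\pm1\}=x^{\kappa/2}(1\mp ux^{-2})(s_\kappa\pm s'_\kappa),\qquad h_\kappa\{0\}=x^{\kappa/2-1}s''_\kappa,
\]
where, with $\pi_n=x^n+x^{-n}$,
\begin{align*}
s_6&=-u^3(3+t^2),\qquad s_6'=1+3t^2,\qquad s_6''=t^2\pi_2+3t(1+t^2),\\[3pt]
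s_4&=-u^3(1+3t)\pi_2-u(3+6t+11t^2),\\
s_4'&=t(3+t)\pi_2+t(11+6t+3t^2),\\
s_4''&=3t(1+3t+t^2)\pi_2+1+3t+18t^2+3t^3+t^4,\\[3pt]
s_0&=t^2(3+t)\pi_4+t(11+32t+13t^2)\pi_2+1+27t+61t^2+23t^3,\\
s_0'&=-u\big((1+3t)\pi_4+(13+32t+11t^2)\pi_2+23+61t+27t^2+t^3\big),\\
s_0''&=-u\big(10t(1+t)\pi_4+(6+55t+55t^2+6t^3)\pi_2+11+79t+79t^2+11t^3\big).
\end{align*}
These nine functions are invariant under $x\mapsto1/x$. Hence $X(x^2)h_\kappa(x)=x^\kappa h_\kappa(1/x)$. Since $X(x)X(1/x)=Y(x)Y(1/x)=I$, we get
\[
M(x)E\,g_\kappa(1/x)^{\mathsf T}=x^\kappa X(x)Y(x)^3h_\kappa(1/x)=x^\kappa E\,g_\kappa(x)^{\mathsf T}.
\]
The matrices $M$ and $E$ are symmetric, so transposing gives the matrix identity of the lemma.

Let $d(x)=(1-tx^2)^8(1-tx^4)$. From $\det X=\det Y=x(1-tx^2)/(1-tx^{-2})$ we get $\det M(x)=x^{10}d(x)/d(1/x)$. The matrix identity then shows that $\det G(x)/d(x)$ is invariant under $x\mapsto1/x$. It has no poles in $|x|\le1$, so it is constant. Its value at $0$ is $1$.

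The first column of $G^{-1}$ is the cross product $g_4\times g_6$ divided by $d(x)$. With $z=ux$, this is
\[
F_0=\frac1{(1-z^2)^7(1-z^4/t)}
\begin{pmatrix}
1+(7+6t)z^2+(7+28t)z^4+(1+14t)z^6\\
-uz^2\big(14+t+(28+7t)z^2+(6+7t)z^4+tz^6\big)\\
z(1+7z^2+7z^4+z^6)
\end{pmatrix}.
\]
Comparison with the specializations listed in \cite[Appendix B]{Di} gives
\[
F_0[\pm1]=(1\mp u)^3f_{\mathrm{even}}(\pm u,\pm u,\pm u,z;u^{-2}),\qquad F_0[0]=f_{\mathrm{odd}}(u,u,u,z;u^{-2}),
\]
where $f_{\mathrm{even}}$ and $f_{\mathrm{odd}}$ are the even and odd parts of $f$ in $z_4$. This says that $F_0=E\,\mathbf f(1,1,1,x)$. Finally, \eqref{Fest} follows from the formula for $F_0$, the congruence $G\equiv I\pmod{ux}$, and the bound $|d(x)|\ge(2/3)^9$ for $|x|\le1$. \qed

\end{document}
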